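\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\XX}{\mathbf{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
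\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Cyclotomic Iwasawa theory over non-abelian fields]{Cyclotomic Iwasawa Theory of Elliptic Curves over Non-abelian Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\QQ$ be an elliptic curve without complex multiplication and $p$ an odd prime. Mazur conjectured that $E$ has a finitely generated Mordell--Weil group over the cyclotomic $\Zp$-extension of every number field. We prove this for the $\ell$-extensions of an abelian field $K$ (unramified at $\ell$ if $\ell$ is supersingular). The prime $\ell$ must avoid a thin set, which is finite for $K=\QQ$ and of logarithmic size for $K$ quadratic. For $K$ imaginary, we also obtain Rohrlich's non-vanishing theorem for tame ray class twists of $\ell$-power order. Both results follow from a non-vanishing theorem modulo $\ell$ that applies to every large prime $\ell$.
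\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $p$ is an odd prime and $E/\QQ$ is an elliptic curve without complex multiplication, of conductor $N_E$ and with newform $f$. The reduction of $E$ at $p$ is arbitrary. Let $\QQ_n$ be the subfield of $\QQ(\mu_{p^n})$ of degree $p^{n-1}$. For a number field $F$ we put $F_n=F\QQ_n$, so that $F_\infty=\bigcup F_n$ is its cyclotomic $\Zp$-extension.

Mazur's conjecture \cite{Ma} predicts that $E(F_\infty)$ is finitely generated. When $F/\QQ$ is abelian, it follows from Kato's Euler system \cite{Ka} and Rohrlich's non-vanishing theorem \cite{Ro}. For other fields, the standard criteria assume that a $p$-primary Selmer group is small \cite{Ma,HM}.

The first non-abelian fields to consider are the abelian extensions of an imaginary quadratic field $K$. Here the Beilinson--Flach elements of \cite{KLZ} supply an Euler system. B\"uy\"ukboduk and Lei \cite{BL} used them to relate the Selmer groups of a twist $f\otimes\alpha$ to the two-variable $p$-adic $L$-function $\mathfrak{L}_f^{(\alpha)}$ of Hida and Perrin-Riou, and they descended to the anticyclotomic line by means of the non-vanishing theorems available there. Mazur's conjecture concerns the cyclotomic line. In weight two, non-vanishing on that line amounts to Rohrlich's theorem for an $L$-function of degree four, which is open. Radziwi\l\l{} and Yang \cite{RY} found non-vanishing twists in degree four, but their conductors are not powers of a given prime.

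We approach the problem through congruences modulo a second prime $\ell$. For a primitive Dirichlet character $\xi$, set
\[
\cL(\xi)=\tau(\xi)L(E,\overline{\xi},1)/\Omega^{\xi(-1)},
\]
with the periods $\Omega^\pm$ fixed below. Let $\cX_n$ be the set of Dirichlet characters of conductor $p^n$ and $p$-power order. For $\ell\neq p$, let $Q_\ell$ be the largest power of $p$ dividing $\ell^{p-1}-1$. Our results are as follows.

\begin{theorem}\label{thm:main}
Let $K$ be an abelian number field of degree $d$. There is a set of primes $\cS$, depending on $E$, $p$ and $K$, with
\[
\#\{\ell\in\cS:\ell\le X\}\ll
\begin{cases}1& \text{if } d=1,\\ \log X& \text{if } d=2,\\ X^{1-2/d}&\text{if } d\ge3,\end{cases}
\]
such that the following hold for every prime $\ell\notin\cS$.

\textup{\textbf{(i)}} Let $F/K$ be a finite Galois extension of $\ell$-power degree. If $E$ is supersingular at $\ell$, assume that $F/K$ is unramified above $\ell$. Then $E(F_\infty)$ is finitely generated. The rank of $E(F_n)$ is constant for $n\ge n_0$, where $n_0$ depends on $F$ only through $\ell$ and the set of primes ramified in $F/K$.

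\textup{\textbf{(ii)}} Suppose that $K$ is imaginary quadratic, and let $\alpha$ be a ray class character of $K$ of $\ell$-power order and conductor prime to $\ell$. Then
\[
L(E/K,\alpha\cdot(\chi\circ N_{K/\QQ}),1)\neq0
\]
for all but finitely many $\chi\in\bigcup_n\cX_n$.
\end{theorem}

In the setting of \cite{BL}, part (ii) and the interpolation formula show that $\mathfrak{L}_f^{(\alpha)}$ is non-zero on the cyclotomic line. Note that $\cS$ does not depend on the degree of $F$ or on its ramification. Both parts are deduced from the next theorem.

\begin{theorem}\label{thm:modl}
Let $\Psi$ be a finite non-empty Galois-stable set of Dirichlet characters. There is a constant $C=C(E,p,\Psi)$ such that for every prime $\ell\neq p$,
\[
\limsup_{n\to\infty}\frac{\#\{(\psi,\chi)\in\Psi\times\cX_n:\cL(\psi\chi)\text{ is not an $\ell$-adic unit}\}}{\#\Psi\cdot\#\cX_n}\le\frac{\log (CQ_\ell)}{2\log\ell}.
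\]
The right-hand side is at most $\frac12+o(1)$ as $\ell\to\infty$.
\end{theorem}

\begin{remark}
These results fall short of Mazur's conjecture in general. The method gives nothing for small $\ell$, nor for characters $\alpha$ whose order is not a prime power. It also leaves open the non-vanishing of the regulator $\mathfrak{Reg}_{\rm ac}$ of \cite{BL}.
\end{remark}

Theorem~\ref{thm:modl} is modelled on the theorems of Washington \cite{Wa} and Horie \cite{Ho} on class numbers. Its anticyclotomic counterparts go back to Vatsal \cite{Va} and Cornut \cite{Co}. For Dirichlet twists, non-vanishing modulo $\ell$ was studied by Ash--Stevens \cite{AS}, Kim--Sun \cite{KS} and Lee--Sun \cite{LS}. As far as we know, their methods do not fix the tame part of the character, which is essential here. Fixing it leads to sums of modular symbols over Teichm\"uller translates. Geng and Zhai \cite{GZ} recently treated such sums modulo $p$, for large $p$, by finding a non-zero difference smaller than $p$. In our problem $\ell$ is fixed and $n$ grows, so the sums are not small.

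We handle them with a gap theorem that is independent of the level (Theorem~\ref{thm:gap}). We cut each geodesic into two outer parts and a short middle part, as is done for continued fractions with a fixed denominator \cite{ABH,Sh}. The outer parts are removed by a form of Bergelson's PET induction \cite{Be}. The middle parts are controlled by a small eigenvalue of a twisted Laplacian, an idea of Phillips--Sarnak \cite{PS} that Petridis--Risager \cite{PR} applied to modular symbols. We also need the joint equidistribution of Hecke orbits used by Vatsal and Cornut, now with a power saving. Lindenstrauss, Mohammadi and Wang \cite{LMW} proved such a theorem for two real factors, and a general version is sketched in \cite{LMY}. We prove the case we need directly, using Ratner's shearing argument \cite{Ra}.

\subsection*{Notation and conventions}
We fix embeddings of $\overline{\QQ}$ into $\mathbb{C}$ and into each $\overline{\QQ}_\ell$. We write $\ee(x)=\exp(2\pi\ii x)$, and $\EE$ denotes an average. A product of Dirichlet characters means the associated primitive character. Put
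\[
[r]^\pm=\frac{\pi\ii}{\Omega^\pm}\Big(\int_{\ii\infty}^rf(z)\,dz\pm\int_{\ii\infty}^{-r}f(z)\,dz\Big)\qquad(r\in\QQ).
\]
By the Manin--Drinfeld theorem, we may take $\Omega^\pm$ to be rational multiples of the N\'eron periods such that all $[r]^\pm$ are integers. If $\xi$ has conductor $m$, Birch's formula reads
\begin{equation}\label{eq:birch}
\cL(\xi)=\sum_{a\bmod m}\xi(a)[a/m]^{\xi(-1)}.
\end{equation}

\section{The analytic theory}

\subsection{A gap theorem for modular symbols}
For $g\in S_2(\Gamma_1(N))$ and $r\in\mathbb{P}^1(\QQ)$, put $c_g(r)=\operatorname{Re}\int_{\ii\infty}^rg(z)\,dz$. This function has period one, so we may evaluate it on $\QQ_p/\Zp=\ZZ[1/p]/\ZZ$. We have $c_g(\gamma r)=c_g(r)+c_g(\gamma\infty)$ for $\gamma\in\Gamma_1(N)$. Hence
\[
\omega_g(\gamma)=\ee(c_g(\gamma\infty))
\]
is a character of $\Gamma_1(N)$ which is trivial on the stabilizer of every cusp. Let $\|g\|^2$ be the \emph{mean value} of $y^2|g|^2$ on $\Gamma_1(N)\backslash\mathbb{H}$. This norm does not depend on $N$ and is invariant under $\mathrm{GL}_2^+(\QQ)$.

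\begin{theorem}\label{thm:gap}
Let $\lambda_1,\dots,\lambda_k\in\Zp^\times$ be algebraic numbers with $\lambda_i/\lambda_j\notin\QQ$ for $i\ne j$. There is a $t_0>0$ with the following property. Let $N\ge1$, let $\cB\subset\Zp^\times$ be a ball, and let $g_1,\dots,g_k\in S_2(\Gamma_1(N))$ satisfy $\|g_i\|\le t_0$. Suppose that for infinitely many $n$,
\[
\sum_{i=1}^kc_{g_i}(\lambda_ia/p^n)\in\ZZ\qquad\text{for all }a\in\cB.
\]
Then every $\omega_{g_i}$ is trivial on $\Gamma_1(N')$, for some $N'$ dividing $N\cdot(p!)^\infty$.
\end{theorem}

It is crucial that $t_0$ is independent of $N$ and $\cB$. In this section, implied constants may depend on $N$, $\cB$ and the $g_i$, but exponents never do. The proof is completed in Section~\ref{sec:proofgap}.

\subsection{Joint equidistribution of Hecke orbits}
Write $N=N_0p^e$ with $p\nmid N_0$, and let $\Delta\subset\SL_2(\ZZ[1/p])$ be the congruence subgroup of type $\Gamma_1(N_0)$. Set
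\[
\XX=\Delta\backslash(\SL_2(\RR)\times\SL_2(\QQ_p)),
\]
with its invariant probability measure and its base point $x_0$. Let $U=\SL_2(\Zp)$, let $U(l)$ be the kernel of reduction modulo $p^l$, and put
\[
\sn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad\sd=\begin{pmatrix}p&0\\0&p^{-1}\end{pmatrix}.
\]
For $l\ge1$, each $\kappa\in U(l)$ acts on $\Zp$ by a M\"obius transformation $b\mapsto\kappa b$, which is a bijective isometry. A matrix computation gives
\begin{equation}\label{eq:mobius}
\kappa\,\sn(b)\sd^R\in\sn(\kappa b)\sd^R\,U(l)\qquad(b\in\Zp,\ R\ge0).
\end{equation}

By strong approximation, functions on $\Gamma_1(N)\backslash\SL_2(\RR)$ may be viewed as $U(e)$-invariant functions on $\XX$. An example is the height, defined on $\mathbb{H}$ by $\hgt(z)=\max_{\gamma\in\SL_2(\ZZ)}\operatorname{Im}\gamma z$. It satisfies $\hgt(x+\ii y)\le\max(y,1/y)$, and $\{\hgt>H\}$ has measure $O(1/H)$.

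Let $|g|$ be the distance from $g\in\SL_2(\RR)$ to $1$ in a fixed left-invariant Riemannian metric. We write $x\sim_{\eta,l}x'$ if $x'=xg\kappa$ with $|g|\le\eta$ and $\kappa\in U(l)$. For $\eta<1$, the set $\{\hgt\le H\}$ can be partitioned into $O((Hp^l/\eta)^3)$ \emph{cells}, within each of which any two points satisfy $\sim_{\eta,l}$.

A function $\varphi$ on $\XX$ has \emph{complexity at most $T$} if $|\varphi|\le1$, if $|\varphi(xg)-\varphi(x)|\le T|g|$ for $g\in\SL_2(\RR)$, and if $\varphi$ is $U(l)$-invariant for some $p^l\le T$.

We use the following consequence of the bounds towards the Ramanujan conjecture \cite{GJ,CHH}. There is an absolute constant $\sigma\in(0,1)$ such that
\begin{equation}\label{eq:mixing}
\Big|\langle g\varphi_1,\varphi_2\rangle-\int\varphi_1\int\overline{\varphi_2}\Big|\ll p^{3l}\|g\|_p^{-\sigma}\|\varphi_1\|_2\|\varphi_2\|_2
\end{equation}
for $g\in\SL_2(\QQ_p)$ and $U(l)$-invariant $\varphi_1,\varphi_2\in L^2(\XX)$. Here $\|g\|_p$ is the largest absolute value of an entry.

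From now on $J$ is a large integer and $q=p^{2J}$.

\begin{defn}
Let $0<\vartheta\le1/10$ and $m=\lfloor\vartheta J\rfloor$. Let $\mathcal{D}$ be the set of $\delta\in\SL_2(\ZZ[1/p])$ with entries in $[-2,2]$ and with $p^{2m}\delta$ integral. For $\gamma\in U$ put
\[
\mathcal{C}(\gamma)=\{\delta\in\mathcal{D}:\gamma\delta\gamma^{-1}\in\mathcal{D}+p^JM_2(\Zp)\}.
\]
We call $\gamma$ \emph{$\vartheta$-generic} if the elements of $\mathcal{C}(\gamma)$ commute with each other.
\end{defn}

\begin{lemma}\label{lem:generic}
For large $J$, the following elements are $\vartheta$-generic.

\textup{(i)} $\operatorname{diag}(\mu,\mu^{-1})\in U$, where $\mu^2$ is a fixed irrational algebraic number of degree at most $1/(3\vartheta)$.

\textup{(ii)} Every $\gamma\in U(l)\setminus U(l+1)$, provided that $3m\le l\le J-5m$.
\end{lemma}

\begin{proof}
Let $\delta\in\mathcal{C}(\gamma)$ and $M=p^{2m}\delta$. Then $\gamma M\gamma^{-1}\equiv M'\bmod p^J$, where $M$ and $M'$ are integer matrices with entries bounded by $2p^{2m}$.

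In case (i), we have $\mu^2M_{12}\equiv M'_{12}\bmod p^J$. The homogenized minimal polynomial of $\mu^2$ therefore takes at $(M'_{12},M_{12})$ an integer value that is divisible by $p^J$ and is $O(p^{2J/3})$. This value is zero, which forces $M_{12}=0$. In the same way $M_{21}=0$.

In case (ii), write $\gamma=1+p^lY$. Since $M\equiv M'\bmod p^l$, we get $M=M'$. So $M$ commutes with $Y$ modulo $p^{J-l}$. Modulo $p$ the matrix $Y$ is non-zero of trace zero, hence not scalar. Its centralizer modulo $p^{J-l}$ thus consists of polynomials in $Y$. Any two of our matrices $M$ therefore commute modulo $p^{5m}$. Their commutator has entries $O(p^{4m})$, so it vanishes.
\end{proof}

\begin{theorem}\label{thm:joint}
For $k\ge1$ and $0<\vartheta\le1/10$ there is a $c=c(k,\vartheta)\in(0,1/2)$ with the following property. Let $\gamma_1,\dots,\gamma_k\in U$ be such that $\gamma_i\gamma_j^{-1}$ is $\vartheta$-generic for $i\neq j$. Let $\varphi_1,\dots,\varphi_k$ have complexity at most $T=q^c$. Then, for any fixed ball $\cB\subset\Zp$,
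\[
\EE_{a\in\cB}\prod_{i=1}^k\varphi_i(x_0\gamma_i\sn(a)\sd^J)=\prod_{i=1}^k\int\varphi_i+O(q^{-c}),
\]
uniformly in the $\gamma_i$ and $\varphi_i$.
\end{theorem}

\begin{proof}
Suppose first that $k=1$. Choose $l\ge1$ with $p^l\ll T$ such that $\varphi_1$ is $U(l)$-invariant and $\cB$ is a union of classes $a_0+p^l\Zp$. By \eqref{eq:mobius}, the average over such a class is
\[
\EE_{|g|\le\eta}\,\EE_{\kappa\in U(l)}\,\varphi_1(x_0\gamma_1\sn(a_0)g\kappa\sd^J)+O(T\eta)
\]
for any $\eta<1$. The main term pairs $\sd^J\varphi_1$ with a probability density of $L^2$-norm $O((T/\eta)^{3/2})$. We conclude from \eqref{eq:mixing}, taking for $\eta$ a small negative power of $q$.

Now let $k\ge2$ and put $c'=c(k-1,\vartheta)$. By induction we may assume that every $\varphi_i$ has mean zero. Choose positive constants $\rho_1,\rho_2,\rho_3,c$ in this order, each sufficiently small in terms of $k,\vartheta,c'$ and its predecessors. Set
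\[
m=\lfloor\vartheta J\rfloor,\quad w=\lfloor\rho_1J\rfloor,\quad r=\lfloor\rho_2J\rfloor,\quad j=4r,\quad\eta=p^{-w},\quad\theta=q^{-\rho_3}.
\]
The $\varphi_i$ are then $U(r)$-invariant. We call a quantity \emph{negligible} if it is $O(q^{-c})$.

\smallskip
\emph{Step 1: aligning the first coordinate.}
For $0\le\nu<p^{2m}$ put $z_\nu=x_0\gamma_1\sn(\nu)\sd^m$. Partition $\{\hgt\le p^w\}$ into $p^{O(w)}$ cells for $\sim_{\eta,5w}$. Call $\nu$ and $\nu'$ \emph{related} if they are equal or if $z_\nu,z_{\nu'}$ lie in the same cell. We may choose $\kappa_\nu\in U(5w)$ so that related indices satisfy $z_{\nu'}\kappa_{\nu'}=z_\nu\kappa_\nu g$ with $|g|\le2\eta$. Put
\[
h_\nu=\sn(\nu)\sd^m\kappa_\nu,\qquad y_i(\nu,b,t)=x_0\gamma_ih_\nu\sn(b)\sd^{t-m}\qquad(b\in\Zp,\ m\le t\le J).
\]
We regard $\nu$ and $b$ as independent uniform random variables. By \eqref{eq:mobius}, the point $y_i(\nu,b,t)$ agrees modulo $U(5w)$ with $x_0\gamma_i\sn(a)\sd^t$, where $a=\nu+p^{2m}(\kappa_\nu b)$ is uniform in $\Zp$.

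Let $\cF_t$ be the $\sigma$-algebra generated by $\nu$ and $b\bmod p^{2(t-m)}$. The conditional expectation of $\prod\varphi_i(y_i(\nu,b,J))$ on $\cF_t$ is
\[
I_t=\EE_{b'\in\Zp}\prod_i\varphi_i\big(y_i(\nu,b,t)\sn(b')\sd^{J-t}\big).
\]
The condition $a\in\cB$ depends only on $\nu$. It thus suffices to show that $\EE|I_m|$ is negligible.

\smallskip
\emph{Step 2: a time at which neighbours spread out.}
We consider the boundedly many times $t=m,m+r,m+2r,\dots$ not exceeding $J-2w$. Let $t^*$ be the last one, and put $\eta_t=2^{-(t-m)/r}\eta$. For a given $b$, we say that two related indices $\nu,\nu'$ are
\begin{itemize}
\item \emph{close at time $t$} if $y_i(\nu,b,t)\sim_{\eta_t/2,\,2(J-t)-2j}y_i(\nu',b,t)$ for all $i\ge2$;
\item \emph{tied at time $t$} if $y_i(\nu,b,t)\sim_{\eta_t,\,2(J-t)-j}y_i(\nu',b,t)$ for all $i\ge2$.
\end{itemize}
Let $M'_t(\nu)$ and $M_t(\nu)$ be the numbers of $\nu'$ that are close to $\nu$ and tied to $\nu$, respectively. Both are $\cF_t$-measurable. Since $\sd^rU(l)\sd^{-r}\subset U(l-2r)$ and $j=4r$, we have
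\begin{equation}\label{eq:monotone}
M_{t+r}\le M'_t.
\end{equation}

We claim that $\EE M_m\ll m$. If $\nu,\nu'$ are tied at time $m$, there are $\delta_1,\delta_2\in\Delta$ with $|\delta_i|\le2\eta$ and
\[
\gamma_i^{-1}\delta_i\gamma_i\in h_\nu U(2J-2m-j)h_{\nu'}^{-1}\qquad(i=1,2).
\]
As $\|h_\nu\|_p=\|h_{\nu'}^{-1}\|_p=p^m$, it follows that $\delta_1\in\mathcal{C}(\gamma_2\gamma_1^{-1})$. Put $\delta=\gamma_1^{-1}\delta_1\gamma_1$ and $\|\delta\|_p=p^l$, so that $l\le2m$. The relation $\delta^{-1}h_\nu\in h_{\nu'}U$ determines $\nu'$ from $\delta_1$ and $\nu$. It also shows that $\delta^{-1}\binom{\nu}{1}$ is integral, so $\delta_1$ determines $\nu$ modulo $p^l$.

By genericity, the integer matrices $p^l\delta_1$ all lie in a single lattice $\ZZ+\ZZ Y$, with $Y$ integral and not scalar. If $p^l\delta_1=x+yY$, then $y\ll p^l$, and the determinant leaves at most two values of $x$ for each $y$. The number of tied pairs is therefore $\ll\sum_{l\le2m}p^l\cdot p^{2m-l}$, which proves the claim.

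Next consider the time $t^*$. By the case $k=1$, applied at times $m$ and $t^*$ to a cut-off function, the points $z_\nu$ and $y_i(\nu,b,t^*)$ have height at most $p^w$ except with negligible probability. Since $J-t^*\le3w$, the indices with this property fall, for each $b$, into $p^{O(kw)}\le p^{m/2}$ groups of pairwise tied indices. Hence, outside an event of negligible probability,
\[
M_m\le p^{m/2}\qquad\text{and}\qquad M_{t^*}>p^m.
\]
Put $Z=p^{mr/(2J)}$, and say that $\nu$ \emph{spreads at time $t$} if $M'_t(\nu)\ge ZM_t(\nu)$. There are at most $J/r$ steps, so \eqref{eq:monotone} and these two inequalities force $\nu$ to spread at some time. Stopping the martingale $I_t$ at the first such time gives
\begin{equation}\label{eq:stop}
\EE|I_m|\le\sum_t\EE\big[\mathbf{1}_{\nu\text{ spreads at }t}\,|I_t|\big]+O(q^{-c}).
\end{equation}

\smallskip
\emph{Step 3: use of the induction hypothesis.}
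Write $y_i=y_i(\nu,b,J)$. For $\mathbf{s}=(s_2,\dots,s_k)$ with $s_i\in p^{-2j}\Zp$, put
\[
\Phi_{\mathbf{s}}=\prod_{i\ge2}\varphi_i(y_i)\overline{\varphi_i(y_i\sn(s_i))},\qquad\mu_{\mathbf{s}}=\prod_{i\ge2}\langle\varphi_i,\sn(s_i)\varphi_i\rangle.
\]
These depend only on $\mathbf{s}$ modulo $p^r$. To obtain $\EE[\Phi_{\mathbf{s}}\mid\cF_{J-w}]$, one replaces each $y_i$ by $y_i\sn(z)$ and averages over $z\in p^{-2w}\Zp$. We claim that
\[
\EE\,\big|\EE[\Phi_{\mathbf{s}}\mid\cF_{J-w}]-\mu_{\mathbf{s}}\big|^2\ll q^{-c'}+p^{15j-\sigma w}.
\]
Indeed, expanding the square produces products of $k-1$ functions that are $U(5w)$-invariant and of complexity at most $p^{5w}\le q^{c'}$. The induction hypothesis replaces each expectation by a product of integrals. The factors of $\Phi_{\mathbf{s}}$ are $U(5j)$-invariant, so \eqref{eq:mixing} evaluates these integrals with the stated error.

The same bound holds for the coarser $\sigma$-algebra $\cF_{t+2j}$. Call an atom of $\cF_t$ \emph{regular} if
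\[
\big|\EE[\Phi_{\mathbf{s}}\mid\cF_{t+2j}]-\mu_{\mathbf{s}}\big|\le p^{-j}
\]
holds on all of it, for every $\mathbf{s}$. There are at most $p^{3jk}$ choices of $\mathbf{s}$, and each atom contains $p^{4j}$ atoms of $\cF_{t+2j}$. By Chebyshev's inequality, the irregular atoms have total probability $\ll p^{O(jk)}(q^{-c'}+p^{-\sigma w})$, which is negligible.

\smallskip
\emph{Step 4: shearing.}
Fix $t$ and $b$, and put $R=J-t$. Define functions of $b'\in\Zp$ by
\[
v_\nu(b')=\prod_{i\ge2}\varphi_i\big(y_i(\nu,b,t)\sn(b')\sd^R\big),\qquad v'_\nu(b')=\overline{\varphi_1\big(y_1(\nu,b,t)\sn(b')\sd^R\big)}.
\]
Then $I_t=\langle v_\nu,v'_\nu\rangle$. For related indices, $\|v'_\nu-v'_{\nu'}\|_2\le2T\eta\le\theta/2$.

Suppose that the atom of $\nu$ is regular, and that for $i\ge2$ we have
\[
y_i(\nu',b,t)=y_i(\nu,b,t)g_i\kappa_i,\qquad|g_i|\le\eta,\qquad\kappa_i=1+p^{2R-2j}Y_i\in U(2R-2j).
\]
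Suppose also that some $Y_i$ is non-zero modulo $p^j$. We claim that
\begin{equation}\label{eq:orth}
|\langle v_\nu,v_{\nu'}\rangle|\le\theta^2/8.
\end{equation}
For a matrix $Y$ put $P_Y(b')=Y_{12}+(Y_{11}-Y_{22})b'-Y_{21}b'^2$, and let $s_i(b')=p^{-2j}P_{Y_i}(b')$. Since $\kappa_ib'\equiv b'+p^{2R}s_i(b')\bmod p^{4R-4j}$, formula \eqref{eq:mobius} gives
\[
\kappa_i\sn(b')\sd^R\in\sn(b')\sd^R\,\sn(s_i(b'))\,U(r).
\]
The class of $\mathbf{s}(b')$ modulo $p^r$ depends only on $b'$ modulo $p^{4j}$. Regularity therefore yields
\[
\langle v_\nu,v_{\nu'}\rangle=\EE_{b'}\,\mu_{\mathbf{s}(b')}+O(T\eta+p^{-j}).
\]
Take $i$ with $Y_i\not\equiv0\bmod p^j$. The trace of $Y_i$ vanishes modulo $p^j$ and $p$ is odd, so the polynomial $P_{Y_i}$ is non-zero modulo $p^j$. Hence $|s_i(b')|_p\ge p^{j/2}$ outside a set of measure $O(p^{-j/4})$. Off that set, \eqref{eq:mixing} gives $\mu_{\mathbf{s}(b')}\ll T^3p^{-\sigma j/2}$. This proves \eqref{eq:orth}.

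\smallskip
\emph{Step 5: counting.}
Keep $t$ and $b$ fixed. Let $\mathcal{E}$ be the set of $\nu$ that spread at time $t$, have a regular atom, and satisfy $|I_t|\ge\theta$. Fix any index $\nu_0$. For each $\nu\in\mathcal{E}$ close to $\nu_0$, choose $g_i,\kappa_i$ with $y_i(\nu,b,t)=y_i(\nu_0,b,t)g_i\kappa_i$ as in the definition of closeness. Sort these $\nu$ into classes according to $(\kappa_i)_{i\ge2}$ modulo $p^{2R-j}$.

Suppose there are $l$ classes, and pick a representative of each. The corresponding vectors $v_\nu$ satisfy \eqref{eq:orth} in pairs, and $|\langle v_\nu,v'_{\nu_0}\rangle|\ge\theta/2$. By Cauchy--Schwarz, $(l\theta/2)^2\le l+l^2\theta^2/8$, so $l\le8\theta^{-2}$. Indices in the same class are tied, so the sum of $1/M_t(\nu)$ over a class is at most $1$. Therefore
\[
\#\mathcal{E}=\sum_{\nu_0}\ \sum_{\substack{\nu\in\mathcal{E}\\ \nu\text{ close to }\nu_0}}\frac1{M'_t(\nu)}\le p^{2m}\cdot\frac{8}{Z\theta^2}.
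\]
Each term of the sum in \eqref{eq:stop} is thus at most $\theta+8/(Z\theta^2)+O(q^{-c})$, which is negligible.
\end{proof}

\subsection{Slowly varying functions}
Fix an integer $D\ge20$ and put $\epsilon=p^{\lceil2J/D\rceil}$, so that $q\mid\epsilon^D$. For large $J$, the ball $\cB$ is stable under all matrices in $U$ congruent to $1$ modulo $\epsilon$. Write
\[
x(a)=x_0\sn(a)\sd^J.
\]

\begin{defn}
Let $Y\in M_2(\Zp)$ be nilpotent and non-zero modulo $p$. A function $h:\cB\to\mathbb{C}$ is \emph{slow in the direction $Y$} if $|h|\le1$, if $h(a)$ depends only on $a$ modulo $q$, and if
\[
|h((1+\epsilon sY)a)-h(a)|\le1/\epsilon\qquad(a\in\cB,\ s\in\ZZ,\ |s|\le\epsilon).
\]
\end{defn}

\begin{proposition}\label{prop:slow}
For each $l$ there is a $c=c(l,D)>0$ with the following property. Let $h_1,\dots,h_l$ be slow, in arbitrary directions, and let $\Lambda$ be a function on $\XX$ of mean zero and complexity $O(1)$. Then
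\[
\EE_{a\in\cB}\,\Lambda(x(a))\,h_1(a)\cdots h_l(a)\ll q^{-c}.
\]
\end{proposition}

\begin{proof}
By a \emph{system} we mean a product of boundedly many factors of two kinds. The first are slow functions, each with a chosen direction. The second are functions $\Lambda(x(\gamma a))$ or their conjugates, where the matrices $\gamma\in U$ are congruent to $1$ modulo $\epsilon$ and distinct modulo $\epsilon^2$.

We describe a \emph{step in the direction $Y$}. Write the system as $h\Phi$, where $h$ collects the slow factors whose direction is congruent to $Y$ modulo $\epsilon^D$. Put $n_s=1+\epsilon sY$. Substituting $n_sa$ for $a$ gives
\[
\EE_a\,h\Phi=\EE_a\,h(a)\,\EE_{1\le s\le\epsilon}\Phi(n_sa)+O(1/\epsilon).
\]
By Cauchy--Schwarz,
\[
|\EE_a\,h\Phi|^2\ll\EE_{s,s'}\big|\EE_a\,\Phi(n_{s-s'}a)\overline{\Phi(a)}\big|+1/\epsilon.
\]
A congruence $\gamma n_{s-s'}\equiv\gamma'\bmod\epsilon^2$ determines $s-s'$ modulo $\epsilon$. So such congruences occur for only a proportion $O(1/\epsilon)$ of the pairs $(s,s')$. Hence there is an $s$ such that $\Phi'=(\Phi\circ n_s)\overline{\Phi}$ is again a system and
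\begin{equation}\label{eq:step}
|\EE_a\,h\Phi|^2\ll|\EE_a\,\Phi'|+1/\epsilon.
\end{equation}
In $\Phi'$, each direction $Y'$ of $\Phi$ is accompanied by $Y''=n_s^{-1}Y'n_s$. Since $Y''-Y=n_s^{-1}(Y'-Y)n_s$, we have for every $i\ge0$:
\begin{itemize}
\item $Y''\equiv Y\bmod\epsilon^i$ if and only if $Y'\equiv Y\bmod\epsilon^i$;
\item in that case, $Y''\equiv Y'\bmod\epsilon^{i+1}$.
\end{itemize}

We claim that the directions in any given class modulo $\epsilon^i$ can all be removed by steps in directions of that class, and that the number of steps is bounded in terms of $D$ and the number of slow factors. For $i=D$, one step suffices. Let $i<D$. By the two properties above, a step within our class never introduces a direction into an unoccupied subclass modulo $\epsilon^{i+1}$. We may therefore empty the occupied subclasses one after another, using the claim for $i+1$.

For $i=0$, the claim removes all slow factors. What remains is a non-empty product of factors of the second kind. By \eqref{eq:mobius}, $\Lambda(x(\gamma a))=\Lambda(x_0\gamma\sn(a)\sd^J)$. By Lemma~\ref{lem:generic}(ii), the quotients of the matrices $\gamma$ are $1/(2D)$-generic. Theorem~\ref{thm:joint} now bounds the average of the final system by a negative power of $q$, and \eqref{eq:step} finishes the proof.
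\end{proof}

\subsection{The twisted Laplacian}
Let $\Gamma=\Gamma_1(N)$, and let $g\in S_2(\Gamma)$ satisfy $\|g\|\le1/20$.

\begin{lemma}\label{lem:eigen}
There are a number $0\le\beta\le8\pi^2\|g\|^2$ and a Laplace eigenfunction $u$ on $\mathbb{H}$, of eigenvalue $\beta(1-\beta)$ and mean square $1$, such that $u(\gamma z)=\omega_g(\gamma)u(z)$ for $\gamma\in\Gamma$. Moreover:

\textup{(i)} If $\beta=0$, then $\omega_g$ is trivial.

\textup{(ii)} The function $u$ and its hyperbolic derivatives of order at most two are $O(\hgt^\beta)$, and $\int_0^1u(x+\ii y)\,dx$ is a constant multiple of $y^\beta$.

\textup{(iii)} For $B\ge1$, the function $W(x)=u(x\cdot\ii B)\,\overline{u(x\cdot\ii B^{-1})}$ on $\Gamma\backslash\SL_2(\RR)$ satisfies $\int W\ge B^{-2\beta}$.
\end{lemma}

\begin{proof}
The function $\ee(\operatorname{Re}\int_{\ii\infty}^zg)$ transforms by $\omega_g$, and its Rayleigh quotient is $4\pi^2\|g\|^2<1/4$. The essential spectrum of the Laplacian on $L^2(\Gamma\backslash\mathbb{H},\omega_g)$ lies in $[1/4,\infty)$. So the bottom of the spectrum is an eigenvalue $\beta(1-\beta)\le4\pi^2\|g\|^2$, with $0\le\beta<1/2$. If $\beta=0$, then $u$ is constant, which gives (i). Part (ii) follows from the Fourier expansions at the cusps, where square integrability excludes the term $y^{1-\beta}$.

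By the mean value property, the average of $u$ over the circle of radius $2\log B$ about $z$ is $u(z)$ times the average of $y^\beta$ over the circle of that radius about $\ii$. Hence $\int W$ equals the latter average. On that circle $y\ge B^{-2}$, which gives (iii).
\end{proof}

\begin{lemma}\label{lem:cusp}
For large $H$ there is a function $\Lambda_H\ge0$ on $\Gamma\backslash\SL_2(\RR)$, of complexity $O(1)$ and with $\int\Lambda_H\asymp1/H$, such that for $B\ge4H$,
\[
\frac{\int\Lambda_HW}{\int\Lambda_H}=C_BH^{2\beta}+O(B^{2\beta}/H).
\]
Here $C_B$ does not depend on $H$.
\end{lemma}

\begin{proof}
Consider the transformations $z\mapsto x+l\,vz/(vz+1)$, with $x\in\RR$ and $l,v>0$. They form an open subset of $\mathrm{PSL}_2(\RR)$, on which Haar measure is $dx\,dl\,dv/(l^2v)$. Fix a non-zero smooth function $\rho$ with values in $[0,1]$ and support in $(1,2)$. The function $\rho(l/H)\rho(v)$ is supported where the image of $\ii$ has imaginary part $\asymp H$. For large $H$ it therefore defines a function $\Lambda_H$ supported in the cusp $\infty$. Changing $H$ is a left translation, so the complexity is bounded.

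Up to hyperbolic distance $O(1/B)$, the images of $\ii B$ and $\ii/B$ are $x+l+\ii l/(vB)$ and $x+\ii lv/B$. Their imaginary parts lie in $[1/B,1]$. Write $u=\sum_mu_m(y)\ee(mx)$ and integrate over $x\in[0,1]$. Up to $O(B^{2\beta-1})$, the left-hand side becomes a smooth average, over $l\asymp H$ and $v\asymp1$, of
\[
\sum_mu_m\big(l/(vB)\big)\,\overline{u_m(lv/B)}\,\ee(ml).
\]
The term $m=0$ is a constant multiple of $(l/B)^{2\beta}$, and it contributes $C_BH^{2\beta}$. By Lemma~\ref{lem:eigen}(ii), $(y\partial_y)^iu_m\ll B^\beta$ for $i\le2$ in this range, uniformly in $m$. Integrating by parts twice in $l$ bounds each remaining term by $O(B^{2\beta}(mH)^{-2})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gap}}\label{sec:proofgap}
By symmetry it suffices to treat $g_1$. Rescaling $a$, we may write the hypothesis as $\sum c_{g_i}(-\lambda_ia/p^n)\in\ZZ$ with $\lambda_1=1$.

For a positive integer $m$, the form $mg(mz)$ has the same norm as $g$, and its symbol is $r\mapsto c_g(mr)$. If $m\mid N'$, the set $\Gamma_1(N')\infty$ is stable under division by $m$. So the conclusion for $mg(mz)$ implies that for $g$, provided that $m$ has no prime factor larger than $p$. We make this substitution twice. First, with $0<m_i<p$ and $m_i\equiv\lambda_i\bmod p$, we arrange that $\lambda_i\equiv1\bmod p$. Then, with a fixed power of $p$ and after passing to a subsequence, we arrange that $p^n=q=p^{2J}$ with $p^J\equiv1\bmod N_0$. Finally, we shrink $\cB$ so that it lies in a single class modulo $p^e$.

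Now $\sd^J\in\Delta$. Let $A_i$ be an integer congruent to $-\lambda_ia$ modulo $q$. Multiplying on the left by $\sd^{-J}\sn(A_i)\in\Delta$, we see that the image of $x(\lambda_ia)$ in $\Gamma\backslash\SL_2(\RR)$ is the transformation $z\mapsto(z+A_i)/q$. Also,
\[
x(\lambda_ia)=x_0\gamma_i\sn(a)\sd^J\gamma_i^{-1},\qquad\gamma_i=\operatorname{diag}(\lambda_i^{1/2},\lambda_i^{-1/2}),\qquad\gamma_1=1.
\]
By Lemma~\ref{lem:generic}(i), Theorem~\ref{thm:joint} applies to these $\gamma_i$ with an exponent $c_1$ depending only on $k$ and the degrees of the $\lambda_i/\lambda_j$. Choose $D\ge10/c_1$ and put $B=\epsilon^3$. Let $c_2=c(2k,D)$ be as in Proposition~\ref{prop:slow}, and let $c_3=\min(c_1,c_2,1/D)$.

Attach $u_i,\beta_i,W_i$ to $g_i$ by Lemma~\ref{lem:eigen}, and put $\beta=\max\beta_i$. We choose $t_0\le1/20$ so small that
\begin{equation}\label{eq:t0}
8k\beta<c_3/2.
\end{equation}
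This choice involves neither $N$ nor $\cB$.

\smallskip
\emph{The product of the $W_i$ is a product of slow functions.}
Choose integers $A_i^*$ with $A_iA_i^*\equiv1\bmod q$ and $N_0\mid A_i^*$. The matrix
\[
\begin{pmatrix}A_i&(A_iA_i^*-1)/q\\q&A_i^*\end{pmatrix}\in\SL_2(\ZZ)
\]
has a bottom row that is constant modulo $N$. It therefore lies in a fixed coset $\Gamma\varsigma_i$. It sends $\infty$ to $A_i/q$, and it sends $(-A_i^*+\ii B)/q$ to $(A_i+\ii B^{-1})/q$. Put
\[
h_i^+(a)=u_i\Big(\frac{A_i+\ii B}q\Big),\qquad h_i^-(a)=u_i\Big(\varsigma_i\cdot\frac{-A_i^*+\ii B}q\Big).
\]
The transformation law of $u_i$ gives
\[
u_i\Big(\frac{A_i+\ii B^{-1}}q\Big)=\ee\big(c_{g_i}(A_i/q)-c_{g_i}(\varsigma_i\infty)\big)\,h_i^-(a).
\]
In particular $h_i^\pm(a)$ depend only on $a$ modulo $q$. By hypothesis $\sum c_{g_i}(A_i/q)$ is an integer. So there is a constant $z_0$ of modulus one with
\begin{equation}\label{eq:key}
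\prod_iW_i(x(\lambda_ia))=z_0\prod_ih_i^+(a)\overline{h_i^-(a)}\qquad(a\in\cB).
\end{equation}

The substitution $a\mapsto a+\epsilon s/\lambda_i$ changes $A_i$ by $-\epsilon s$. The substitution $a\mapsto a/(1+\epsilon s\lambda_iN_0a)$ changes $A_i^*$ by $-\epsilon sN_0$. For $|s|\le\epsilon$, the argument of $u_i$ in $h_i^+$, respectively $h_i^-$, moves by a hyperbolic distance $O(\epsilon^2/B)=O(1/\epsilon)$, through points of height at most $q$. By Lemma~\ref{lem:eigen}(ii), each $h_i^\pm$ is thus $O(q^\beta)$ times a slow function.

\smallskip
\emph{Comparison of two estimates.}
Let $\Lambda$ have mean zero and complexity $O(1)$. Proposition~\ref{prop:slow} and \eqref{eq:key} give
\[
\EE_{a\in\cB}\,\Lambda(x(a))\prod_iW_i(x(\lambda_ia))\ll q^{2k\beta-c_2}.
\]
We evaluate the same average with Theorem~\ref{thm:joint}. Multiply $W_i$ by $\min(1,q/\hgt)$. This does not change its values at the points $x(\lambda_ia)$, and it changes its integral by $O(q^{4\beta-1})$. The result is $O(q^{4\beta})$ times a function of complexity $O(B)$, and $B\ll q^{c_1/2}$. The average is therefore
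\[
\int\Lambda W_1\cdot\prod_{i\ge2}\int W_i+O(q^{4k\beta-c_1}).
\]
By Lemma~\ref{lem:eigen}(iii), we conclude that $\int\Lambda W_1\ll q^{6k\beta-c_3}$.

Take $\Lambda=\Lambda_H-\int\Lambda_H$ with $H\asymp q^{c_3/2}$. Lemma~\ref{lem:cusp} gives
\[
C_BH^{2\beta_1}=\int W_1+O(q^{6k\beta-c_3/2}).
\]
Comparing this for $H$ and $2H$, and using $\int W_1\ge q^{-2\beta}$, we obtain
\[
4^{\beta_1}-1\ll q^{8k\beta-c_3/2}.
\]
Let $q\to\infty$. By \eqref{eq:t0} we get $\beta_1=0$, so $\omega_{g_1}$ is trivial by Lemma~\ref{lem:eigen}(i). \qed

\section{Iwasawa theory}

\subsection{Twisted $L$-values modulo $\ell$}
We begin with a bound for translates of a cusp form.

\begin{lemma}\label{lem:translate}
Let $g\in S_2(\Gamma_1(N))$, where $p^e\,\|\,N$ and $e\ge1$. Let $Q\ge p^e$ be a power of $p$, and write $g_b(z)=g(z+b/Q)$.

\textup{(i)} Let $NQ^2\mid N'$ and $v\equiv1\bmod p^e$. There is a $\delta\in\Gamma_0(N')$, independent of $g$, such that $g_b|\delta=g_{bv}$ for all $b$.

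\textup{(ii)} Let $(t_b)_{b\bmod Q}$ be real numbers whose sum over each class modulo $Q/p$ vanishes. Then $\|\sum t_bg_b\|^2\le p^e\|g\|^2\sum t_b^2$.
\end{lemma}

\begin{proof}
Choose $\delta\in\Gamma_1(N)\cap\Gamma_0(N')$ whose lower right entry has square congruent to $v$ modulo $Q$. Then $\sn(b/Q)\,\delta\,\sn(-bv/Q)\in\Gamma_1(N)$, which gives (i).

Let $g^{(m)}$ be the part of the Fourier expansion of $g$ supported on the class $m$ modulo $Q$. These parts are orthogonal. By (i), $g^{(m)}$ and $g^{(mv)}$ have the same norm, so $\|g^{(m)}\|^2\le p^eQ^{-1}\|g\|^2$ for $p\nmid m$. Now $\sum t_bg_b=\sum\widehat t(m)g^{(m)}$, where $\widehat t(m)=\sum t_b\ee(mb/Q)$ vanishes for $p\mid m$. Parseval's identity gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modl}]
We may assume that $\Psi$ is the Galois orbit of a single character $\psi$. For large $n$, multiplication by a fixed character of $p$-power order and $p$-power conductor permutes $\cX_n$. So we may assume that $\psi=\psi'\psi''$, where $\psi'$ has conductor $M$ prime to $p$ and $\psi''$ is a character modulo $p$. By enlarging $C$ we may discard finitely many $\ell$. In this proof, implied constants depend only on $E$, $p$ and $\psi$.

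Let $\mathcal{O}=\ZZ[\psi]$, with $\ZZ$-basis $(o_j)$, and put
\[
\phi(r)=\sum_{b\bmod M}\psi'(b)[r+b/M]^{\psi(-1)}.
\]
Then $\phi(-r)=\psi''(-1)\phi(r)$. We can write $\phi=\sum c_{g_j}o_j$ with $g_j\in S_2(\Gamma_1(N))$ and $N=pN_EM^2$. Let $p^e\,\|\,N$, and put $R_n=\mathcal{O}\otimes_\ZZ\ZZ[\mu_{p^n}]$. For a character $\chi_n\in\cX_n$, set
\[
\theta_n=\sum_{a\in(\ZZ/p^n)^\times}\psi''(a)\phi(a/p^n)\otimes\chi_n(a)\in R_{n-1}.
\]
The ring homomorphisms $R_{n-1}\to\overline{\QQ}$ correspond bijectively to the pairs in $\Psi\times\cX_n$. By \eqref{eq:birch} and the Chinese remainder theorem, each sends $\theta_n$ to the corresponding value of $\cL$, up to a root of unity.

\smallskip
\emph{Step 1: descent to a fixed ring.}
Let $Q=p^s$ be the product of $p^eQ_\ell$ and the $p$-part of $[\QQ(\psi):\QQ]$. Put $R=R_s$ and $\xi=\ee(1/Q)$. The residue fields of $R_1$ above $\ell$ contain no root of unity of order $pQ$. Hence each maximal ideal of $R$ above $\ell$ remains maximal in $R_{n-1}$ for $n>s$.

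Let $\fa_n$ be the intersection of the maximal ideals $\fm\subset R$ above $\ell$ with $\theta_n\in\fm R_{n-1}$. As $\ell$ is unramified in these rings, the proportion $\varrho_n$ of non-units satisfies
\[
[R:\fa_n]^{1/\operatorname{rank}R}=\ell^{\varrho_n}.
\]
There are finitely many possibilities for $\fa_n$. Let $\fa$ be one that occurs infinitely often, and put $\varepsilon=[R:\fa]^{-1/\operatorname{rank}R}$. We must show that $Q\varepsilon^2\gg1$. Suppose instead that $Q\varepsilon^2$ is smaller than a suitable constant.

Let $\fa_n=\fa$ with $n\ge2s$, and choose $\chi_n$ so that $\chi_n(1+p^{n-s})=\xi$. The normalized trace $R_{n-1}\to R$ fixes $\mu_Q$ and kills the other roots of unity of $p$-power order. Apply it to $\chi_n(a)^{-1}\theta_n$, where $a\equiv1\bmod Q$. The surviving terms are those indexed by $a\zeta(1+p^{n-s}b)$ with $\zeta\in\mu_{p-1}\subset\Zp^\times$. The contributions of $\zeta$ and $-\zeta$ agree, and $\ell$ is odd. We obtain
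\begin{equation}\label{eq:relation}
\sum_\zeta\phi_\zeta(\zeta a/p^n)\in\fa,\qquad\text{where}\quad\phi_\zeta(r)=\sum_{b\bmod Q}\psi''(\zeta)\,\phi(r+\zeta b/Q)\otimes\xi^b.
\end{equation}
Here $\zeta$ runs over representatives of $\mu_{p-1}/\{\pm1\}$, including $1$. Their ratios are irrational.

\smallskip
\emph{Step 2: a short linear form.}
The elements $x=o_j\otimes\xi^b$ with $0\le b<Q-Q/p$ form a basis of $R$. By Minkowski's theorem, there is a non-zero additive map $\st:R\to\RR$ with $\st(\fa)\subset\ZZ$ and $|\st(x)|\le\varepsilon$ on this basis. For each basis element $x$,
\[
\st(x\phi_\zeta(r))=\sum_{j,b}t_{j,b}\,c_{g_j}(r+\zeta b/Q),\qquad t_{j,b}=\st\big(x\cdot(\psi''(\zeta)o_j\otimes\xi^b)\big)\ll\varepsilon.
\]
The sums of $t_{j,b}$ over classes of $b$ modulo $Q/p$ vanish. By Lemma~\ref{lem:translate}(ii), the function $\st(x\phi_\zeta)$ is the symbol $c_g$ of a form of level $NQ^2$ with $\|g\|^2\ll Q\varepsilon^2$.

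Theorem~\ref{thm:gap} now applies to \eqref{eq:relation}, because its constant $t_0$ does not depend on the level. It provides a multiple $N'$ of $NQ^2$, dividing $N(p!)^\infty$, such that $\st(x\phi_1(\gamma\infty))\in\ZZ$ for all $x$ and all $\gamma\in\Gamma_1(N')$. In other words $\st(\fb)\subset\ZZ$, where $\fb\subset R$ is the ideal generated by the periods $\phi_1(\gamma\infty)$.

\smallskip
\emph{Step 3: the ideal $\fb$ is prime to $\ell$.}
The matrices $\delta$ of Lemma~\ref{lem:translate}(i) normalize $\Gamma_1(N')$. So the set of these periods is stable under $\xi\mapsto\xi^v$ for $v\equiv1\bmod p^e$. Summing over $v$, we find that $\fb$ contains $Qp^{-e}\varpi(\gamma)$ for $\gamma\in\Gamma_1(N')$, where
\[
\varpi(\gamma)=\sum_{b\bmod p^e}\phi(\gamma\infty+b/p^e)\otimes\ee(b/p^e).
\]
This is a homomorphism $\Gamma_1(Np^{2e})\to R_e$ that does not depend on $\ell$.

Under any ring homomorphism $R_e\to\mathbb{C}$, the holomorphic part of $\varpi$ in the Eichler--Shimura decomposition is a non-zero multiple of
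\[
\sum_{m\equiv m_0\,(p^e)}\psi^\dagger(m)\,a_m(f)\,\ee(mz),
\]
for some $m_0$ prime to $p$ and some conjugate $\psi^\dagger$ of $\psi'$. This form is non-zero, since $E$ has no complex multiplication and so $a_m(f)\neq0$ for a set of primes $m$ of density one. Hence the values of $\varpi$ generate an ideal of finite index in $R_e$. For large $\ell$, both that index and $[\Gamma_1(Np^{2e}):\Gamma_1(N')]$ are prime to $\ell$. Therefore $\fa+\fb=R$, and $\st(R)\subset\ZZ$. This is impossible, because $\st\neq0$ and $\varepsilon<1$.

\smallskip
For the last assertion, note that $Q_\ell=|\ell-\zeta|_p^{-1}$ for some $\zeta\in\mu_{p-1}$. Ridout's $p$-adic form of Roth's theorem \cite[\S6.2]{BG} gives $|x-\zeta|_p\ge x^{-1-o(1)}$ for integers $x\to\infty$. Thus
\begin{equation}\label{eq:ridout}
Q_\ell\le\ell^{1+o(1)},
\end{equation}
as required.
\end{proof}

\subsection{Selmer groups and descent}
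Let $\Psi$ be the character group of $\Gal(K/\QQ)$, and let $C$ be given by Theorem~\ref{thm:modl}. We let $\cS$ consist of the primes with
\begin{equation}\label{eq:bad}
\ell^2\le(CQ_\ell)^d,
\end{equation}
together with finitely many others. These are the divisors of $6pdN_E(p^2-1)\operatorname{disc}(K)$, the primes at which the ratios of $\Omega^\pm$ to the N\'eron periods are not units, and the primes at which the $\ell$-adic representation of $E$ is not surjective \cite{Se}. One further finite set is added in Section~\ref{sec:line}.

A prime $\ell\in[X,2X]$ satisfying \eqref{eq:bad} lies in one of $p-1$ classes modulo a power of $p$ of size $\asymp X^{2/d}$. There are $O(1+X^{1-2/d})$ such integers. For $d=1$, there are only finitely many such primes in all, by \eqref{eq:ridout}. So $\cS$ has the size stated in Theorem~\ref{thm:main}.

Fix $\ell\notin\cS$. The bound in Theorem~\ref{thm:modl} is then less than $1/d$, so
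\begin{equation}\label{eq:good}
\text{for all large $n$, some $\chi\in\cX_n$ makes $\textstyle\prod_{\psi\in\Psi}\cL(\psi\chi)$ an $\ell$-adic unit.}
\end{equation}

Write $\Sel$ for the $\ell^\infty$-Selmer group of $E$. We use the following consequence of Kato's Euler system \cite{Ka}. It is contained in part (b) of the first main theorem of Bullach and Honnor \cite{BH}.

\begin{theorem}[Kato, Bullach--Honnor]\label{thm:kato}
Let $\ell>3$ be a prime at which the $\ell$-adic representation of $E$ is surjective. Let $K'$ be an abelian field of conductor $m$ prime to $\ell$. Then the Mazur--Tate element $\sum_{a\in(\ZZ/m)^\times}([a/m]^++[a/m]^-)\sigma_a$, normalized by the N\'eron periods, annihilates $\Sel(K')$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Put $P=\Gal(F/K)$ and $G_n=\Gal(K_n/K)$, so that $\Gal(F_n/K)=P\times G_n$. Let $\chi$ be as in \eqref{eq:good}. Its restriction $\eta$ to the cyclic $p$-group $G_n$ is faithful. A superscript $\eta$ denotes the $\eta$-eigenspace after extension of scalars to $\ZZ_\ell[\eta]$. This is an exact functor.

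The characters of $\Gal(K_n/\QQ)$ extending $\eta$ are the $\psi\chi$ with $\psi\in\Psi$. Apply Theorem~\ref{thm:kato} to the field cut out by each of them. Since $\ell\nmid[K_n:\QQ]$, we get $\Sel(K_n)^\eta=0$ from \eqref{eq:birch} and \eqref{eq:good}. We shall deduce that $\Sel(F_n)^\eta=0$ for large $n$.

Let $v$ be a prime of $K$, and let $V$ be a finite Galois module over $K_v$ of $\ell$-power order. Only finitely many primes of $K_\infty$ lie above $v$, so $H^0(K_\infty\otimes_KK_v,V)$ is finite. For large $n$, it follows that no faithful character of $G_n$ occurs in $H^0(K_n\otimes K_v,V)$. An $\ell$-group has a non-zero fixed vector in every non-zero $\ell$-primary module. Hence
\begin{equation}\label{eq:local}
H^0(F_n\otimes K_v,V)^{\eta^{\pm1}}=0
\end{equation}
for $n$ beyond a bound depending only on $v$ and $V$.

We have $E(K_n)[\ell]=0$ by surjectivity, and so $E(F_n)[\ell]=0$. Every $P$-invariant element of $\Sel(F_n)^\eta$ is therefore the restriction of a class $x\in H^1(K_n,E[\ell^\infty])^\eta$. We check that $x$ satisfies the Selmer condition above each prime $v$. The obstruction lies in $H^1(P,E(F_n\otimes K_v))^\eta$.
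\begin{itemize}
\item If $v$ is unramified in $F$ and $E$ has good reduction at $v$, this group vanishes by Lang's theorem. This leaves finitely many $v$.
\item If $v\nmid\ell$, we may replace $E(F_n\otimes K_v)$ by its $\ell$-primary torsion. The $\eta$-part of that torsion vanishes by \eqref{eq:local} with $V=E[\ell]$.
\item If $v\mid\ell$ ramifies in $F$, then $E$ is ordinary at $\ell$. Let $V^+\subset E[\ell^\infty]$ be the kernel of reduction and $V^-$ the quotient. By \cite[Proposition 2.2]{Gr}, the local Selmer condition is the maximal divisible subgroup of the image of $H^1(V^+)$. The image of $x$ in $H^1(K_n\otimes K_v,V^-)$ dies over $F_n$. It thus vanishes, by inflation-restriction and \eqref{eq:local} with $V=V^-[\ell]$. So $x$ comes from $H^1(K_n\otimes K_v,V^+)^\eta$. This group is divisible by \eqref{eq:local}, because $H^2(V^+[\ell])$ is dual to $H^0(V^-[\ell])$.
\end{itemize}
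Hence $x\in\Sel(K_n)^\eta=0$. As $P$ is an $\ell$-group, $\Sel(F_n)^\eta=0$.

So $\eta$ does not occur in $E(F_n)\otimes\overline{\QQ}$. The faithful characters of $G_n$ are conjugate over $\QQ$, so none of them occurs. This means that $E(F_n)$ and $E(F_{n-1})$ have the same rank. The lower bound on $n$ depends on $F$ only through $\ell$ and the ramified primes.

Finally, the torsion subgroup of $E(F_\infty)$ is finite \cite{Ri}, say of order $t$. If the rank is constant from $n_0$ on, then $tE(F_\infty)\subset E(F_{n_0})$. Hence $E(F_\infty)$ is finitely generated.
\end{proof}

\subsection{Non-vanishing on the cyclotomic line}\label{sec:line}
Let $K$ be imaginary quadratic, and let $H_\fm$ be its ray class group modulo $\fm$. We only consider ideals $\fm$ modulo which the roots of unity of $K$ are distinct. The base change of $f$ to $K$ is cuspidal, and its modular symbols give the following standard analogue of \eqref{eq:birch}; see \cite{Ha,Hi}.

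There are a period $\Omega_K\in\mathbb{C}^\times$ and elements $\Theta_\fm\in\ZZ[H_\fm]$ with the following property. Let $\xi$ be a ray class character of conductor $\fm$, and let $\ff$ be a square-free ideal prime to $\fm$. Then, up to a root of unity,
\begin{equation}\label{eq:bianchi}
\xi(\Theta_{\fm\ff})=\prod_{\fq\mid\ff}\big(1-a_\fq\overline{\xi}(\fq)+\epsilon_\fq\overline{\xi}(\fq)^2\big)\cdot\frac{\tau_K(\xi)L(E/K,\overline{\xi},1)}{\Omega_K}.
\end{equation}
Here $\tau_K(\xi)$ is the Gauss sum and $a_\fq\in\ZZ$ is the Hecke eigenvalue. The number $\epsilon_\fq$ is $1$ at primes of good reduction and $0$ otherwise.

Write $\chi_K=\chi\circ N_{K/\QQ}$, and let $\fm_n$ be its conductor for $\chi\in\cX_n$. We have $L(E/K,\overline{\chi}_K,s)=\prod_{\psi\in\Psi}L(E,\overline{\psi\chi},s)$. So $\chi_K(\Theta_{\fm_n})$ equals
\[
\frac{\Omega^+\Omega^-}{\Omega_K}\prod_{\psi\in\Psi}\cL(\psi\chi),
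\]
up to an algebraic factor that is a unit away from $p\operatorname{disc}(K)$. Some of these values are non-zero, so $\Omega^+\Omega^-/\Omega_K$ is algebraic. We add to $\cS$ the finitely many primes at which it is not a unit.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\ff$ be the conductor of $\alpha$. It is square-free because it is prime to $\ell$, and it is prime to $p$ because $\ell\nmid p(p^2-1)$. Let $n$ be large, and let $\chi$ be as in \eqref{eq:good}. Then $\chi_K(\Theta_{\fm_n})$ is an $\ell$-adic unit.

For $\fq\mid\ff$, the polynomial $1-a_\fq X+\epsilon_\fq X^2$ has at most two roots in $\overline{\mathbb{F}}_\ell$. The order of $\chi_K(\fq)$ is a power of $p$ tending to infinity with $n$. So the Euler factors in \eqref{eq:bianchi} are units for large $n$, and $\chi_K(\Theta_{\fm_n\ff})$ is a unit.

Since $\alpha$ has $\ell$-power order, $(\overline{\alpha}\chi_K)(\Theta_{\fm_n\ff})$ is congruent to this unit modulo the maximal ideal. In particular it is non-zero. The element $\Theta_{\fm_n\ff}$ has integer coefficients, and $\Gal(\overline{\QQ}/\QQ(\alpha))$ acts transitively on $\cX_n$. Hence $(\overline{\alpha}\chi_K)(\Theta_{\fm_n\ff})\ne0$ for every $\chi\in\cX_n$. The character $\overline{\alpha}\chi_K$ has conductor $\fm_n\ff$, so \eqref{eq:bianchi} gives $L(E/K,\alpha\overline{\chi}_K,1)\neq0$ for all these $\chi$.
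\end{proof}

\end{document}
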